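\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\U}{\dot{\mathbf U}}
\newcommand{\Bd}{\dot{\mathbf B}}
\newcommand{\B}{\mathbf B}
\newcommand{\UU}{\dot{\mathcal U}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\M}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HOM}{\operatorname{HOM}}
\newcommand{\END}{\operatorname{END}}
\newcommand{\add}{\operatorname{add}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\qbin}[2]{\begin{bmatrix}#1\\#2\end{bmatrix}}

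\title{Categorified quantum groups and the canonical basis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when the indecomposable 1-morphisms of the Khovanov--Lauda--Rouquier 2-category lift Lusztig's canonical basis of the modified quantum group. With the geometric parameters, they do so for every symmetric Cartan datum over a field of characteristic zero. This was predicted by Webster, who proved it in finite type. For a connected Dynkin diagram the only other cases are $A_1$ and $A_2$, where any field is allowed. The proof compares the 2-category with the quiver Hecke algebras of a framed diagram. The same comparison shows that in symmetric type every structure constant of multiplication in the canonical basis is a sum of quantum integers.
\end{abstract}

\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction}

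A basis with positive structure constants is best explained by a category in which it counts the indecomposable objects. For Lusztig's modified form $\U$ of quantum $\mathfrak{sl}_2$, Lauda \cite{Lau} found such an explanation. He constructed a 2-category $\UU$ with three properties. Its split Grothendieck ring is the integral form of $\U$, its graded Homs lift a semilinear form on $\U$, and its indecomposable 1-morphisms lift the canonical basis $\Bd$. In \cite{KLMS} these results were shown to hold over $\Z$.

Khovanov--Lauda \cite{KL3} and Rouquier \cite{Rou1} defined $\UU$ for every Cartan datum, and Brundan \cite{Bru} showed that their definitions agree. The first two properties hold in general, by \cite{KL3} and Webster's nondegeneracy theorem \cite{W3}. The third is more delicate. For one half of the quantum group it was proved in symmetric type and characteristic zero by Varagnolo--Vasserot \cite{VV} and Rouquier \cite{Rou2}. For the whole of $\U$, Webster \cite{W1} proved it in types $ADE$, again in characteristic zero. He predicted it for all symmetric types and left this open.

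Two recent results point the same way. Fang and He \cite{FH2,FH3} proved Lusztig's conjecture that the structure constants of $\Bd$ are positive in symmetric type. Lee \cite{Lee} showed that the indecomposable 1-morphisms of $\UU$ form a crystal isomorphic to that of $\U$. Neither result identifies the classes of these 1-morphisms, and that is what we do here.

\subsection{Why is infinite type harder?}

The canonical basis is characterized, up to sign, by bar invariance and almost orthonormality. In $\UU$ this becomes a statement about degrees: an indecomposable should have no endomorphisms of negative degree, and only scalars in degree zero. A category with this property is called mixed. Quiver Hecke algebras give mixed categories because they are Ext algebras of perverse sheaves. Those sheaves only see the generators $F_i$, while $\UU$ also contains the $E_i$.

In finite type a lowest weight module has a highest weight vector, and starting from that vector one can trade every $E_i$ for $F$'s. In infinite type there is no such vector. However, any given word in the $E_i$ can be traded for $F$'s by starting from an extremal vector that is far enough from the lowest one. We show that this exchange can be made on 2-morphisms as well.

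\subsection{What is proved here}

\begin{itemize}
\item For a symmetric Cartan datum, a field of characteristic zero and the geometric parameters, the self-dual indecomposable 1-morphisms of $\UU$ lift $\Bd$ (Theorem~\ref{thm_main}).
\item For a connected diagram this is the whole range of validity, apart from types $A_1$ and $A_2$, where the statement holds over every field. In every other symmetric type it fails in every positive characteristic. For a nonsymmetric Cartan matrix it fails for every choice of parameters (Theorem~\ref{thm_main}).
\item For any Cartan datum and any parameters, $\UU$ is mixed if and only if certain categories of projective modules over quiver Hecke algebras are mixed (Theorem~\ref{thm_reduction}). Both statements above are deduced from this.
\item In symmetric type, every structure constant of multiplication in $\Bd$ is a structure constant in one half of a larger quantum group. It is therefore a sum of quantum integers (Theorem~\ref{thm_constants}).
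\item The canonical basis of the tensor product of a lowest and a highest weight module is lifted by a quotient of $\UU$ (Corollary~\ref{cor_tensor}).
\end{itemize}
We do not treat Webster's categories for tensor products with three or more factors of both kinds.

\subsubsection{Framing and extremal objects}

The plan of the reduction comes from the thickening method of Fang and He \cite{FH1,FH2}. They attach a new vertex to each vertex of the diagram and exhaust a lowest weight module by Demazure submodules, working with vectors and canonical bases. The use of full functors to transport mixedness comes from \cite{W1}. What we add is Proposition~\ref{prop_extremal}, which says that acting on an extremal object is a full functor, together with a degree estimate (Lemma~\ref{lem_degree}) that carries the conclusion back to $\UU$. We do not use the positivity theorems of Fang and He.

\subsubsection{Obstructions}

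Failures in positive characteristic were found by Williamson \cite{Wil} for quiver Hecke algebras of type $A$, starting from the Kashiwara--Saito singularity in type $A_5$ and from examples of Polo. Webster \cite{W1} noted that his theorem cannot extend to nonsymmetric types in general, since positivity fails there. Our examples cover each diagram and each prime. They are computations of local intersection forms in the spirit of \cite{JMW}. The positive result in type $A_2$ rests on McNamara's theorem for type $A_4$ \cite{McN}.

\subsubsection{Structure constants}

Structure constants of $\Bd$ were realized in one half of a larger quantum group by Fu--Shoji \cite{FS} in affine type $A$, and by Fang--He \cite{FH1} when one factor is spherical parabolic. Theorem~\ref{thm_constants} has no such restriction. It gives a new proof of the multiplication positivity of \cite{FH3} and strengthens it to unimodality.

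\section{$\U$ and its canonical basis}

Let $(I,\cdot)$ be a Cartan datum with $I$ finite. Put $d_i=(i\cdot i)/2$ and $a_{ij}=(i\cdot j)/d_i$, and normalize so that the $d_i$ have no common factor. The datum is \emph{symmetric} if all $d_i=1$.

For a weight $\lambda$ write $\lambda_i=\langle i,\lambda\rangle$. We take a weight lattice in which the simple roots $\alpha_i$ are linearly independent and every tuple of integers occurs as $(\lambda_i)_{i\in I}$. Nothing is lost, because everything attached below to a source weight $\lambda$ depends only on the integers $\lambda_i$.

Let $\mathbf f$ and $\U$ be the algebras of \cite{Lus}, with $v=q$, and let $\mathcal A=\Z[q,q^{-1}]$. The two embeddings of $\mathbf f$ are written $x\mapsto x^\pm$. With quantum binomials taken at $q^{d_i}$, we have
\begin{align}
E_i^{(a)}F_i^{(b)}1_\lambda&=\sum_j\qbin{a-b+\lambda_i}{j}F_i^{(b-j)}E_i^{(a-j)}1_\lambda,\label{eq_EF}\\
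F_i^{(a)}E_i^{(b)}1_\lambda&=\sum_j\qbin{a-b-\lambda_i}{j}E_i^{(b-j)}F_i^{(a-j)}1_\lambda.\label{eq_FE}
\end{align}
Both algebras carry Lusztig's bilinear form $(\,,)$. As in \cite{Lau} we set $\langle x,y\rangle=\overline{(x,\bar y)}$, expanded as a Laurent series in $q$.

\begin{prop}[Lusztig {\cite[14.2.3, 25.2.1, 26.3.1]{Lus}}]\label{prop_Lus}
The canonical bases $\B\subset\mathbf f$ and $\Bd\subset\U$ are bar invariant $\mathcal A$-bases of the integral forms, and they have the following properties.
\begin{enumerate}[(a)]
\item For basis elements $b,b'$ we have $\langle b,b'\rangle\in\delta_{b,b'}+q\Z[[q]]$.
\item If $x$ is integral and bar invariant and $\langle x,x\rangle\in1+q\Z[[q]]$, then $x$ or $-x$ is a basis element.
\item The elements of $\Bd$ are indexed as $b_1\diamondsuit_\lambda b_2$ with $b_1,b_2\in\B$. The coefficient of $b_1\diamondsuit_\lambda b_2$ in $b_1^+b_2^-1_\lambda$ is $1$.
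\end{enumerate}
\end{prop}

\section{Review of quiver Hecke algebras and the 2-category $\UU$}

Fix a field $\Bbbk$ in which the $d_i$ are invertible. This condition is empty in symmetric type. We need it only in order to quote \cite[Theorem A]{W3}.

\subsection{Graded categories}

All our categories are $\Bbbk$-linear, additive and idempotent complete. They have a shift $\{1\}$ and a contravariant duality that reverses the shift. The graded spaces
\[
\HOM(X,Y)=\bigoplus_s\operatorname{Hom}(X\{s\},Y)
\]
are bounded below and finite dimensional in each degree. Such a category has the Krull--Schmidt property. Its split Grothendieck group $K_0$ is free over $\mathcal A$ on the indecomposables up to shift, and objects with the same class are isomorphic. The quotient by an ideal stable under shift and duality is a category of the same kind.

We write $\add(\cdots)$ for closure under sums, shifts and summands. We write $\ord(X)$ for the lowest degree occurring in $\END(X)$.

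\subsection{Quiver Hecke algebras}

A choice of \emph{parameters} is a family of polynomials $Q_{ij}(x,y)=Q_{ji}(y,x)$ for $i\ne j$. Each is homogeneous of degree $-2\,i\cdot j$ when $\deg x=2d_i$ and $\deg y=2d_j$, and the coefficient of $x^{-a_{ij}}$ is nonzero. In symmetric type the parameters are \emph{geometric} if
\[
Q_{ij}(x,y)=(-1)^{h_{ij}}(x-y)^{h_{ij}+h_{ji}},
\]
where $h_{ij}$ counts the arrows $i\to j$ in an orientation of the Dynkin diagram.

Let $\R$ be the monoidal category of finitely generated graded projective modules over the quiver Hecke algebras \cite{KL1,KL2,Rou1}. It is generated by objects $\F_i$. Morphisms between the words $\F_{\mathbf i}=\F_{i_1}\cdots\F_{i_n}$ are diagrams with dots of degree $2d_i$ and crossings of degree $-i\cdot j$. A double crossing of colours $i\neq j$ equals $Q_{ij}$ evaluated on the dots.

The basis theorem says that a basis of morphisms is given by one reduced diagram for each permutation respecting colours, multiplied by a monomial in the dots. Moreover $K_0(\R)$ is the integral form of $\mathbf f$, duality lifts the bar involution, and $\dim_q\HOM(X,Y)=\langle[X],[Y]\rangle$ for self-dual $X,Y$.

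\begin{prop}\label{prop_half}
With geometric parameters, every element of $\B$ is the class of an object of $\R$ in the following cases:
\begin{enumerate}[(a)]
\item the datum is symmetric and $\operatorname{char}\Bbbk=0$ \cite{VV,Rou2};
\item the datum is of type $A_n$ with $n\le4$, and $\Bbbk$ is arbitrary \cite{McN}.
\end{enumerate}
\end{prop}

Part (b) is \cite[Theorem 1.1]{McN} together with the remark on $A_4$ in the introduction of that paper. Cluster monomials are classes of simple modules in every characteristic, and for $n\le4$ the cluster algebra has finite type, so they form a basis. In both parts only the characteristic of $\Bbbk$ matters, since the simple modules are absolutely irreducible \cite{KL1}.

\subsection{The 2-category $\UU$}

Let $\UU$ be the Karoubi envelope of the 2-category of \cite{KL3,Rou1} with parameters $Q$; see \cite{Bru,BHLW} for its presentations. Its objects are the weights. Its 1-morphisms are generated by $\E_i\one_\lambda$ and $\F_i\one_\lambda$, and a \emph{word} is a composite of these. We write $\UU\one_\lambda$ for the category of 1-morphisms with source $\lambda$.

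We use only the following facts. They are in \cite{KL3,BHLW}, with the nondegeneracy needed for (U3) and (U4) supplied by \cite{W3}.

\begin{enumerate}[(U1)]
\item $\E_i$ and $\F_i$ are biadjoint up to shift. The cup and the cap between $\one_\lambda$ and $\E_i\F_i\one_\lambda$ have degree $d_i(1-\lambda_i)$. Those between $\one_\lambda$ and $\F_i\E_i\one_\lambda$ have degree $d_i(1+\lambda_i)$.
\item Downward strands satisfy the quiver Hecke relations, and so do upward strands. This gives functors $\R\to\UU\one_\lambda$ lifting $x\mapsto x^\mp1_\lambda$. We write the downward one as $T\mapsto T\one_\lambda$.
\item The ring $\Pi=\END(\one_\lambda)$ is a polynomial ring on dotted bubbles of positive degree. For words $X,Y$, the space $\HOM(X,Y)$ is free over $\Pi$, which acts on the far right. A basis is given by one diagram with the least number of crossings for each pairing of endpoints that respects colours and orientations, with any number of dots at a chosen point of each strand. In particular
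\[
\HOM(T\one_\lambda,T'\one_\lambda)=\HOM_\R(T,T')\otimes\Pi\qquad(T,T'\in\R).
\]
\item $K_0(\UU)$ is the integral form of $\U$. Reflecting diagrams in a horizontal line and reversing orientations is a duality that lifts the bar involution. For self-dual $X,Y$ we have $\dim_q\HOM(X,Y)=\dim_q\Pi\cdot\langle[X],[Y]\rangle$.
\item A bubble moved across a strand of another colour becomes a nonzero multiple of itself, plus terms made of bubbles of lower degree and dots on that strand.
\end{enumerate}

By (U4) we have $\E_i\F_j\cong\F_j\E_i$ for $i\ne j$. Also $\E_i\F_i\one_\lambda\in\add(\F_i\E_i\one_\lambda,\one_\lambda)$, and likewise with $\E$ and $\F$ exchanged. Hence every indecomposable lies in $\add(\F_{\mathbf k}\E_{\mathbf l}\one_\lambda)$ for some words $\mathbf k,\mathbf l$. It also lies in $\add(\E_{\mathbf l}\F_{\mathbf k}\one_\lambda)$ for some other pair of words.

\section{Tight objects}

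The following term is borrowed from Lusztig's tight monomials.

\begin{defn}
An object $T$ is \emph{tight} if it is self-dual and $\dim_q\END(T)\in1+q\N[[q]]$. A category is \emph{mixed} if every object is a direct sum of shifts of tight objects.
\end{defn}

A tight object is indecomposable, and no nontrivial shift of it is self-dual.

\begin{lem}\label{lem_tight}
The following hold in $\R$ and in $\UU$.
\begin{enumerate}[(a)]
\item An object is tight if and only if its class is, up to sign, a canonical basis element.
\item If $T,T'$ are tight and not isomorphic, then $\HOM(T,T')$ lies in positive degrees.
\item If every canonical basis element is the class of an object, then the category is mixed.
\end{enumerate}
\end{lem}

\begin{proof}
An object is self-dual exactly when its class is bar invariant. So (a) follows from Proposition~\ref{prop_Lus} and the formulas for $\dim_q\HOM$. In (b) the two classes are linearly independent, so they come from different basis elements and Proposition~\ref{prop_Lus}(a) applies. In (c) the given objects are tight by (a). Their classes span $K_0$, so there are no other indecomposables up to shift.
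\end{proof}

\begin{defn}
Let $\Phi\colon\mathcal C\to\mathcal C'$ be a graded functor that commutes with duality on objects. We call $\Phi$ \emph{almost full} if there is a commutative graded algebra $S=\Bbbk\oplus S_{>0}$ such that $\Phi$ extends to graded surjections
\[
\HOM(X,Y)\otimes S\longrightarrow\HOM(\Phi X,\Phi Y)
\]
compatible with composition.
\end{defn}

An almost full functor followed by a full one is almost full. Every functor used below is given by composing with self-dual 1-morphisms and passing to a quotient, so it commutes with duality.

\begin{lem}\label{lem_transfer}
Let $\Phi$ be almost full and let $P,P'$ be indecomposable.
\begin{enumerate}[(a)]
\item $\Phi P$ is zero or indecomposable. If $P$ is tight, then $\Phi P$ is zero or tight.
\item If $\Phi P\cong\Phi P'\neq0$, then $P\cong P'$.
\item Suppose that $\Phi$ is injective on $\END(P)$ in degrees $\le0$ and that $\Phi P$ is a sum of shifts of tight objects. Then $P$ is a shift of a tight object.
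\end{enumerate}
\end{lem}

\begin{proof}
Let $O$ be the degree zero part of $\END(P)\otimes S$. Reduction modulo $S_{>0}$ maps $O$ onto the local ring $\END(P)_0$. The kernel is nilpotent because $\END(P)$ is bounded below. Thus $O$ is local, and $\END(\Phi P)_0$ is a quotient of it. This proves the first claim in (a). The second is clear from the degrees.

For (b), lift an isomorphism and its inverse to elements $f,g$ of degree zero with coefficients in $S$. Then $gf$ is a unit of $O$. Reducing modulo $S_{>0}$ shows that $P$ is a summand of $P'$.

In (c) the object $\Phi P$ is nonzero, hence indecomposable. After shifting $P$ we may assume that $\Phi P$ is tight. Applying (b) to $P$ and its dual shows that $P$ is self-dual. The part of $\END(P)$ in degrees $\le0$ embeds in that of $\END(\Phi P)$, which is $\Bbbk$.
\end{proof}

\section{Extremal objects}

In this section $J$ is any Cartan datum containing $I$, with parameters extending $Q$ and with all $d_j$ invertible in $\Bbbk$. We write $\R_J$ and $\UU_J$ for its categories. A diagram coloured by $I$ may be read in $\UU_J$, with any source weight that has the same $I$-coordinates. The words $\mathbf j,\mathbf k,\mathbf l$ always have their letters in $I$.

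\subsection{Two estimates}

\begin{lem}\label{lem_separate}
Let $\Theta,\Theta'$ be products, possibly empty, of divided powers $\F_j^{(n)}$. Assume that the colours $j$ occurring in them lie in $J\setminus I$ and are distinct and pairwise orthogonal. For 1-morphisms $X,Y$ of $\UU$ with the same source and target, juxtaposition gives an isomorphism
\[
\HOM_{\UU}(X,Y)\otimes S\;\cong\;\HOM_{\UU_J}(\Theta'X\Theta,\Theta'Y\Theta).
\]
Here $S$ is the polynomial ring generated by the symmetric polynomials in the dots of each divided power in $\Theta,\Theta'$, and by the bubbles with colours in $J\setminus I$.
\end{lem}

\begin{proof}
We may take $X,Y$ to be words. First replace each divided power by an ordinary power. A pairing of endpoints respects colours, so it consists of a pairing for $X,Y$ and a permutation of each power. We choose the diagrams of (U3) by drawing these side by side.

The bubbles coloured by $I$ now lie to the right of $\Theta$, whereas juxtaposition puts them to its left. By (U5) this is a triangular change of polynomial generators. So we obtain the stated isomorphism, with a nilHecke algebra in place of each ring of symmetric polynomials. Cutting by the idempotents that define the divided powers leaves the symmetric polynomials.
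\end{proof}

\begin{lem}\label{lem_degree}
Let $X$ be a 1-morphism of $\UU_J$ from $\zeta$ to $\kappa$. Let $u\ne0$ be a homogeneous endomorphism of $X$ that factors through one of the objects below, where $Z$ is arbitrary. Then $\deg u$ has the lower bound shown:
\[
\begin{array}{ll}
Z\F_i\one_\zeta:&2d_i(1-\zeta_i)+\ord(X\E_i),\\
Z\E_i\one_\zeta:&2d_i(1+\zeta_i)+\ord(X\F_i),\\
\one_\kappa\F_iZ:&2d_i(1+\kappa_i)+\ord(\E_iX).
\end{array}
\]
\end{lem}

\begin{proof}
We may assume $u=gf$ with $f\colon X\to Z\F_i$ and $g\colon Z\F_i\to X$ homogeneous. Adjunction gives $f'\colon X\E_i\to Z$ and $g'\colon Z\to X\E_i$ such that $u$ is the composite
\[
X\xrightarrow{\ \mathrm{cup}\ }X\E_i\F_i\xrightarrow{\ (g'f')\F_i\ }X\E_i\F_i\xrightarrow{\ \mathrm{cap}\ }X .
\]
Since $g'f'$ is a nonzero endomorphism of $X\E_i$, the first bound follows from (U1). The other two are proved in the same way, closing the extra strand on the right and on the left respectively.
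\end{proof}

\subsection{Trading $\E$'s for $\F$'s}

Let $\zeta$ be a weight for $J$ with $\zeta_i\le0$ for all $i\in I$. Define $\M_\zeta$ to be the quotient of $\UU_J\one_\zeta$ by the 2-morphisms that factor through sums of objects $Z\F_i\one_\zeta$, with $i\in I$ and $Z$ in $\UU_J$. The 2-category $\UU_J$ acts on $\M_\zeta$ from the left. We write $\xi$ for the image of $\one_\zeta$, so that $Z\xi$ is the image of $Z$.

The next proposition lifts to objects the extremal vectors and Demazure submodules of Kashiwara \cite{Kas}.

\begin{prop}\label{prop_extremal}
For every word $\mathbf l$ there is a product $D$ of divided powers $\E_i^{(a)}$ with $i\in I$, going from $\zeta$ to some weight $\nu$, such that:
\begin{enumerate}[(i)]
\item the functor $\UU_J\one_\nu\to\M_\zeta$, $Z\mapsto ZD\xi$, is full;
\item $\E_{\mathbf l}\xi\in\add(\F_{\mathbf j}D\xi:\mathbf j\text{ a word in }I)$.
\end{enumerate}
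\end{prop}

\begin{proof}
We may assume $\xi\ne0$. Let $W$ be the Weyl group of $I$. Let $V\subset K_0(\M_\zeta)\otimes\Q(q)$ be the module generated by $[\xi]$ under the $E_i,F_i$ with $i\in I$.

\emph{Weights.} Put $a=-\zeta_i$. By \eqref{eq_FE} the object $\F_i\E_i^{a+1}\xi$ has class zero, so it is zero. By adjunction
\[
\END(\E_i^{a+1}\xi)\cong\HOM(\E_i^a\xi,\F_i\E_i^{a+1}\xi)=0 .
\]
Hence $V$ is an integrable module of lowest weight $\zeta$ \cite[3.5]{Lus}. Its set of weights is $W$-stable and lies in $\zeta+\sum_{i\in I}\N\alpha_i$.

Let $\nu=w\zeta$. One of $\pm w^{-1}\alpha_i$ is a negative root, so $\nu+\alpha_i$ and $\nu-\alpha_i$ are not both weights of $V$. Considering the $\alpha_i$-string through $\nu$, we see that $\nu+\alpha_i$ is not a weight if $\nu_i\ge0$, and $\nu-\alpha_i$ is not a weight if $\nu_i\le0$. Thus for a product $D$ of divided powers coloured by $I$, with target $\nu\in W\zeta$,
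\begin{equation}\label{eq_extremal}
\E_iD\xi=0\quad\text{if }\nu_i\ge0,\qquad\qquad\F_iD\xi=0\quad\text{if }\nu_i\le0 .
\end{equation}

\emph{Construction of $D$.} We use induction on the length of $\mathbf l$, keeping the target of $D$ in $W\zeta$. For the empty word take $D=\one_\zeta$. Suppose that $D$ works for $\mathbf l$, and consider the word $i\mathbf l$.

If $\nu_i\ge0$, put $D'=D$. Otherwise put $a=-\nu_i$ and $D'=\E_i^{(a)}D$, with target $\nu'=s_i\nu$. In the second case \eqref{eq_FE} and \eqref{eq_extremal} give an isomorphism
\[
\varphi\colon\F_i^{(a)}D'\xi\longrightarrow D\xi .
\]
So in both cases $\E_{\mathbf l}\xi$ lies in $\add(\F_{\mathbf j}D'\xi:\mathbf j)$, and $\E_iD'\xi=0$. Commuting $\E_i$ to the right through $\F_{\mathbf j}$ shows that this subcategory is stable under $\E_i$. This proves (ii) for $D'$.

\emph{Fullness.} It remains to prove (i) when $D'\ne D$. Write $\eta=D\xi$ and $\eta'=\E_i^{(a)}\eta$. Since $\nu'_i=a$, equation \eqref{eq_EF} gives
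\[
\E_i^{(a)}\F_i^{(a)}\one_{\nu'}\cong\one_{\nu'}\oplus C,
\]
where $C$ is a sum of shifts of $\F_i^{(t)}\E_i^{(t)}\one_{\nu'}$ with $t>0$. Let $\iota$ and $\pi$ be the inclusion and projection for the first summand. As $C\eta'=0$, the maps $\iota\eta'$ and $\pi\eta'$ are inverse to each other. Therefore $\theta=(\E_i^{(a)}\varphi)\circ(\iota\eta')$ is an automorphism of $\eta'$.

Take any $f\colon Z\eta'\to Z'\eta'$. By (i) for $D$ we have $f=g\eta$ for some $g\colon Z\E_i^{(a)}\to Z'\E_i^{(a)}$. Put
\[
h=(Z'\pi)\circ(g\F_i^{(a)})\circ(Z\iota)\colon Z\longrightarrow Z'.
\]
The interchange law for $g$ and $\varphi$ gives $h\eta'=(Z'\theta^{-1})\circ f\circ(Z\theta)$. The interchange law for $h$ and $\theta$ then gives
\[
f=(Z'\theta)\circ(h\eta')\circ(Z\theta^{-1})=h\eta'.\qedhere
\]
\end{proof}

\begin{rem}\label{rem_mirror}
The proof uses only adjunction, the interchange law and identities in $K_0$. The identities are preserved by the symmetries $\omega$ and $\sigma$ of $\U$. So the same proof gives two variants.
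\begin{enumerate}[(a)]
\item Let $\zeta_i\ge0$ for $i\in I$, and let $\M^+_\zeta$ be the quotient of $\UU_J\one_\zeta$ by the objects $Z\E_i\one_\zeta$ with $i\in I$. The proposition holds in $\M_\zeta^+$ with $\E$ and $\F$ exchanged.
\item Let $\kappa_i\ge0$ for $i\in I$, and let ${}_\kappa\M$ be the quotient of $\one_\kappa\UU_J$ by the objects $\one_\kappa\F_iZ$ with $i\in I$. The proposition holds in ${}_\kappa\M$ with all composites reversed.
\end{enumerate}
\end{rem}

\section{The framed diagram}

Let $\tilde I=I\sqcup\{i':i\in I\}$, where $d_{i'}=d_i$, $i\cdot i'=-d_i$, and $i'$ is orthogonal to every other vertex. Put $Q_{ii'}(x,y)=x-y$, and let the remaining new parameters be $1$. If $I$ is symmetric with geometric parameters, then so is $\tilde I$.

For $\mu\in\N^I$ define
\[
\Theta_\mu=\prod_{i\in I}\F_{i'}^{(\mu_i)},\qquad
\T_\mu=\add(\F_{\mathbf k}\Theta_\mu\F_{\mathbf j}:\mathbf j,\mathbf k\text{ words in }I)\subset\R_{\tilde I}.
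\]
These categories are a version of Webster's tensor product categories \cite{W2}, with $\Theta_\mu$ as a red line. We write $\Theta_N$ and $\T_N$ when all $\mu_i$ equal $N$. Note that $\Theta_\mu$ commutes with each $\E_i$, $i\in I$, up to isomorphism, and raises the $i$th coordinate of a weight by $\mu_i$.

\begin{lem}\label{lem_replace}
Let $J\supset\tilde I$ and let $P\in\UU\one_\lambda$ be indecomposable. For each $N$ choose a weight $\zeta$ for $J$ with $\zeta_i=\lambda_i-N$ for $i\in I$. If $N$ is large enough, then:
\begin{enumerate}[(a)]
\item the functor $\UU\one_\lambda\to\M_\zeta$, $X\mapsto X\Theta_N\xi$, is almost full, and is injective on $\END(P)$ in degrees $\le0$;
\item there is $D$ satisfying Proposition~\ref{prop_extremal}(i) and an indecomposable $T\in\T_N$ such that $P\Theta_N\xi\cong TD\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
The functor is almost full by Lemma~\ref{lem_separate}. The same lemma shows that
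\[
\ord(P\Theta_N\E_i)=\ord(P\E_i\Theta_N)=\ord(P\E_i),
\]
which does not depend on $N$. By Lemma~\ref{lem_degree}, the endomorphisms of $P\Theta_N$ that vanish in $\M_\zeta$ have degree at least
\[
\min_{i\in I}\bigl(2d_i(1+N-\lambda_i)+\ord(P\E_i)\bigr).
\]
This is positive for large $N$, which proves (a). In particular $P\Theta_N\xi$ is indecomposable.

Choose $\mathbf k,\mathbf l$ with $P\in\add(\F_{\mathbf k}\E_{\mathbf l}\one_\lambda)$, and take $D$ from Proposition~\ref{prop_extremal} for $\mathbf l$. Then
\[
P\Theta_N\xi\in\add(\F_{\mathbf k}\Theta_N\E_{\mathbf l}\xi)\subset\add(\F_{\mathbf k}\Theta_N\F_{\mathbf j}D\xi:\mathbf j).
\]
The functor $\T_N\to\M_\zeta$, $T\mapsto TD\xi$, is almost full by (U3) and Proposition~\ref{prop_extremal}(i). So it sends indecomposables to indecomposables or zero, and (b) follows from the Krull--Schmidt property.
\end{proof}

\begin{thm}\label{thm_reduction}
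For any Cartan datum and any parameters, $\UU$ is mixed if and only if $\T_\mu$ is mixed for all $\mu\in\N^I$.
\end{thm}

\begin{proof}
Take $J=\tilde I$. Suppose that the $\T_\mu$ are mixed, and let $P$ be an indecomposable of $\UU$. In Lemma~\ref{lem_replace}(b) the object $T$ is a shift of a tight object. By Lemma~\ref{lem_transfer}(a), so is $TD\xi\cong P\Theta_N\xi$. By Lemma~\ref{lem_transfer}(c), so is $P$.

Conversely, suppose that $\UU$ is mixed. Let $P\in\add(\F_{\mathbf k}\Theta_\mu\F_{\mathbf j})$ be indecomposable. Choose $\zeta$ with $\zeta_i=N$ for $i\in I$, and work in $\M_\zeta^+$.

The functor $T\mapsto T\xi$ from $\T_\mu$ to $\M^+_\zeta$ is almost full by (U3). Also by (U3), the number $\ord(P\F_i)$ can be computed in $\R_{\tilde I}$, so it does not depend on $N$. By the second bound in Lemma~\ref{lem_degree}, the functor is injective on $\END(P)$ in degrees $\le0$ once $N$ is large.

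Apply Remark~\ref{rem_mirror}(a) to the word $\mathbf j$. It gives a product $D$ of divided powers $\F_i^{(a)}$ such that
\[
P\xi\in\add(\F_{\mathbf k}\Theta_\mu\E_{\mathbf l}D\xi:\mathbf l)=\add(\F_{\mathbf k}\E_{\mathbf l}\Theta_\mu D\xi:\mathbf l).
\]
The functor $X\mapsto X\Theta_\mu D\xi$, defined on $\UU\one_\lambda$ for the appropriate $\lambda$, is almost full by Lemma~\ref{lem_separate} and the fullness attached to $D$. Since $\UU$ is mixed, $P\xi$ is a sum of shifts of tight objects. Lemma~\ref{lem_transfer}(c) finishes the proof.
\end{proof}

The next proposition is a direct computation, carried out in Section~\ref{sec_examples}.

\begin{prop}\label{prop_fail}
Let the Dynkin diagram be connected. Some $\T_\mu$ is not mixed in each of the following cases:
\begin{enumerate}[(a)]
\item the datum is symmetric and not of type $A_1$ or $A_2$, the parameters are geometric, and $\operatorname{char}\Bbbk>0$;
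\item the datum is not symmetric, and the parameters are arbitrary.
\end{enumerate}
\end{prop}

\section{Categorification of Lusztig's $\Bd$}

\subsection{The indecomposable 1-morphisms}

\begin{thm}\label{thm_main}
Let the Dynkin diagram be connected. Take geometric parameters if the datum is symmetric, and any parameters otherwise. The following are equivalent.
\begin{enumerate}[(a)]
\item There are 1-morphisms $P_b$ of $\UU$, for $b\in\Bd$, with $[P_b]=b$, and the $P_b\{s\}$ are exactly the indecomposable 1-morphisms.
\item $\UU$ is mixed.
\item The datum is symmetric and $\operatorname{char}\Bbbk=0$, or the datum is of type $A_1$ or $A_2$.
\end{enumerate}
For a symmetric datum in characteristic zero, (a) and (b) hold without the assumption of connectedness.
\end{thm}

\begin{proof}
Lemma~\ref{lem_tight}(c) shows that (a) implies (b). Theorem~\ref{thm_reduction} and Proposition~\ref{prop_fail} show that (b) implies (c).

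Assume (c); connectedness plays no role from here on. The framed diagrams of $A_1$ and $A_2$ are $A_2$ and $A_4$. So Proposition~\ref{prop_half} applies to both $I$ and $\tilde I$. By Lemma~\ref{lem_tight}(c) the category $\R_{\tilde I}$ is mixed, and hence so is each $\T_\mu$. By Theorem~\ref{thm_reduction}, $\UU$ is mixed.

The classes of the tight objects therefore form a basis of $K_0(\UU)$, and this basis is contained in $\pm\Bd$. So for each $b\in\Bd$ there is exactly one tight object $P_b$ with $[P_b]=\pm b$.

To find the sign, write $b=b_1\diamondsuit_\lambda b_2$. By Proposition~\ref{prop_half} and (U2), the element $b_1^+b_2^-1_\lambda$ is the class of a 1-morphism. Hence the coefficient of $[P_b]$ in it lies in $\N[q,q^{-1}]$. The coefficient of $b$ is $1$ by Proposition~\ref{prop_Lus}(c), so $[P_b]=b$.
\end{proof}

When these conditions hold, $\HOM(P_b,P_{b'})$ is a summand of a free graded $\Pi$-module. It is thus free, of graded rank $\langle b,b'\rangle\in\delta_{b,b'}+q\N[[q]]$. So all three properties proved in \cite{Lau} for $\mathfrak{sl}_2$ hold in exactly the cases listed in (c).

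\begin{cor}\label{cor_tensor}
Assume the conditions of Theorem~\ref{thm_main}, and let $\lambda,\mu$ be dominant. Consider the quotient of $\UU\one_{\mu-\lambda}$ by the objects $Z\E_i^{\lambda_i+1}\one_{\mu-\lambda}$ and $Z\F_i^{\mu_i+1}\one_{\mu-\lambda}$. It is mixed, and its Grothendieck group is the integral form of the tensor product ${}^\omega\Lambda_\lambda\otimes\Lambda_\mu$ of the simple modules with lowest weight $-\lambda$ and highest weight $\mu$. Its tight objects lift the canonical basis.
\end{cor}

\begin{proof}
Let $K$ be the $\Q(q)$-span of the classes of the objects listed. By \cite[23.3, 25.2]{Lus} we have $\U1_{\mu-\lambda}/K\cong{}^\omega\Lambda_\lambda\otimes\Lambda_\mu$, the space $K$ is spanned by a subset of $\Bd$, and the remaining elements of $\Bd1_{\mu-\lambda}$ give the canonical basis of the tensor product. Now $P_b$ vanishes in the quotient exactly when it is a summand of a shift of a listed object. By Theorem~\ref{thm_main} this happens exactly when $b\in K$. The other $P_b$ stay tight and pairwise nonisomorphic by Lemma~\ref{lem_transfer}.
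\end{proof}

\subsection{Structure constants}

Let $I$ be symmetric. Let $\hat I=I\sqcup I'\sqcup I''$ be obtained by attaching two new vertices $i'$ and $i''$ to each $i$, and let $\hat\B$ be the canonical basis of its algebra $\mathbf f$. For either of the bases $\Bd$ and $\hat\B$, write $bb'=\sum_cm_{b,b'}^c\,c$.

\begin{thm}\label{thm_constants}
For $b,b'\in\Bd$ there are $t,t'\in\hat\B$ and an injection $c\mapsto\hat c$ from $\{c\in\Bd:m_{b,b'}^c\ne0\}$ to $\hat\B$ such that
\[
m_{b,b'}^c=m_{t,t'}^{\hat c}.
\]
Consequently every $m_{b,b'}^c$ is a sum of quantum integers $[n]=q^{n-1}+q^{n-3}+\dots+q^{1-n}$ with $n\ge1$.
\end{thm}

\begin{proof}
Work over $\Q$ with geometric parameters and $J=\hat I$. We may assume that $P_bP_{b'}$ is defined, say from $\lambda$ to $\nu$. Let $\Theta'$ and $\Theta''$ be the objects $\Theta_N$ for the two framings. Choose $\zeta$ with $\zeta_i=\lambda_i-N$, and let $\kappa$ be the target of $\Theta''P_bP_{b'}\Theta'\one_\zeta$. Then $\kappa_i=\nu_i+N$.

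For large $N$, Lemma~\ref{lem_replace} gives an isomorphism $P_{b'}\Theta'\cong T'D'$ in $\M_\zeta$. Its mirror image, proved with Remark~\ref{rem_mirror}(b) and the third bound of Lemma~\ref{lem_degree}, gives $\Theta''P_b\cong DT$ in ${}_\kappa\M$. The objects $T,T'$ are indecomposable in the mixed category $\R_J$. Their images are nonzero and self-dual, so they are tight. Put $t=[T]$ and $t'=[T']$; these lie in $\hat\B$ by Proposition~\ref{prop_half}.

Let $\mathcal N$ be the quotient of $\one_\kappa\UU_J\one_\zeta$ by both ideals. The ideal defining $\M_\zeta$ is stable under composition on the left, and the one defining ${}_\kappa\M$ is stable under composition on the right. Hence in $\mathcal N$
\begin{equation}\label{eq_two_sided}
\Theta''P_bP_{b'}\Theta'\;\cong\;\Theta''P_bT'D'\;\cong\;DTT'D'.
\end{equation}

Consider the functors $\Phi(X)=\Theta''X\Theta'$ and $\Psi(Y)=DYD'$ into $\mathcal N$. The first is defined on $\one_\nu\UU\one_\lambda$, and the second on the part of $\R_J$ with the same weight as $TT'$. The first is almost full by Lemma~\ref{lem_separate}. The second is almost full by (U3) and the fullness attached to $D$ and to $D'$, applied one after the other.

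Only finitely many $P_c$ occur in $P_bP_{b'}$. By Lemma~\ref{lem_separate},
\[
\ord(\Theta''P_c\Theta'\E_i)=\ord(P_c\E_i),\qquad\ord(\E_i\Theta''P_c\Theta')=\ord(\E_iP_c).
\]
So for large $N$, Lemma~\ref{lem_degree} shows that neither ideal contains a nonzero endomorphism of $\Theta''P_c\Theta'$ of degree zero. Thus $\Phi P_c\ne0$.

By Lemma~\ref{lem_transfer}, each of $\Phi$ and $\Psi$ sends the tight objects it does not kill to pairwise nonisomorphic tight objects. Comparing multiplicities in \eqref{eq_two_sided} proves the first claim.

In Lusztig's construction \cite[Chapters 9, 13]{Lus}, the product $tt'$ is the direct image of a simple perverse sheaf of geometric origin under a projective map. The coefficient of $q^j$ in $m_{t,t'}^{\hat c}$ is the multiplicity of a simple perverse sheaf in the $j$th perverse cohomology of this direct image. By the relative hard Lefschetz theorem \cite[6.2.10]{BBD}, these multiplicities $m_j$ satisfy $m_j=m_{-j}$ and $m_j\ge m_{j+2}$ for $j\ge0$. This proves the second claim.
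\end{proof}

\section{Proof of Proposition~\ref{prop_fail}}\label{sec_examples}

\subsection{An intersection form}

Let $P=\F_{i_1}^{(n_1)}\cdots\F_{i_r}^{(n_r)}$. Write $n_s=l_s+k_s$ and put $L_s=\F_{i_s}^{(l_s)}$, $K_s=\F_{i_s}^{(k_s)}$. We consider two situations.
\begin{enumerate}[(I)]
\item The colours $i_s\in I$ are distinct. Put $X=L_1\cdots L_rK_1\cdots K_r$.
\item The colours are distinct except that $i_1=i_r=i$. Insert a \emph{wall} $\Theta=\F_{i'}^{(N)}$ in $P$ just before the last factor, with $N$ large. Put $X=L_1\cdots L_{r-1}K_1\,\Theta\,L_rK_2\cdots K_r$.
\end{enumerate}
In either case $P$ and $X$ are self-dual objects of some $\T_\mu$.

Let $\Lambda$ be the ring of polynomials that are symmetric in the dots of each of the $r$ factors of $P$. Let $\Lambda'\supset\Lambda$ be the ring of those symmetric in the dots of each $L_s$ and each $K_s$. Then
\[
H=\Lambda'/\Lambda_{>0}\Lambda'=\bigotimes_sH^*(\mathrm{Gr}(k_s,n_s);\Bbbk).
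\]
Let $e\in\Lambda'$ be the product of the $Q_{i_si_t}(x,y)$, taken over all $s<t$ with $i_s\ne i_t$, all dot variables $x$ of $K_s$, and all dot variables $y$ of $L_t$. Put
\[
\delta=\tfrac12\deg e-\sum_sd_{i_s}k_sl_s .
\]

\begin{lem}\label{lem_form}
The object $P$ is tight, and there is a nonzero map $P\to X$ of degree $\delta$. A shift of $P$ is a summand of $X$ if and only if $e\ne0$ in $H$.
\end{lem}

\begin{proof}
Consider case (I). The basis theorem gives $\END(P)=\Lambda$, so $P$ is tight. Let $X'=L_1K_1\cdots L_rK_r$, and let $\tau\colon X'\to X$ be the diagram that moves the factors into position. It crosses only strands of different colours, so $\tau$ followed by its reflection is multiplication by $e$.

By the basis theorem, every map $P\to X$ is $\tau$ composed with a unique map $P\to X'$, and dually for maps $X\to P$. By the theory of the nilHecke algebra \cite{Lau,KLMS}, the spaces $\HOM(P,X')$ and $\HOM(X',P)$ are free of rank one over $\Lambda'$, on generators of degree $-\sum d_{i_s}k_sl_s$. The composite of these generators with $f\in\Lambda'$ inserted is $\pm\partial f$. Here $\partial\colon\Lambda'\to\Lambda$ is the divided difference operator that induces integration on $H$.

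This gives the map of degree $\delta$. It also shows that the composites $P\to X\to P$ are the elements $\partial(ef)$ with $f\in\Lambda'$. A shift of $P$ is a summand of $X$ exactly when one of them has a nonzero constant term. By Poincar\'e duality this means that $e\ne0$ in $H$.

Now consider case (II). Basis diagrams in which a strand of colour $i$ crosses the wall have degree tending to infinity with $N$. All basis diagrams have degree bounded below independently of $N$. So a pair of maps exhibiting a shift of $P$ as a summand of $X$ has degrees in a range independent of $N$.

For large $N$, in this range and in $\END(P)$ in degrees $\le0$, no strand of colour $i$ crosses the wall. The other strands pass through it freely. The argument for case (I) now applies, with the symmetric polynomials in the dots of the wall as extra central scalars.
\end{proof}

If $k_t=1$ and $x_t$ is the dot on $K_t$, then the $t$th factor of $H$ is $\Bbbk[x_t]/(x_t^{n_t})$. In it the $j$th elementary symmetric polynomial in the dots of $L_t$ equals $(-x_t)^j$, so
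\begin{equation}\label{eq_diagonal}
\prod_{y\text{ on }L_t}(x-y)=\sum_{j=0}^{l_t}x^{l_t-j}x_t^j .
\end{equation}

\subsection{Symmetric type in characteristic $p$}

It is enough to find $P$ and $X$ such that $e\ne0$ in $H$ over $\Q$ but $e=0$ in $H$ over $\Bbbk$. Indeed, $\R_{\tilde I}$ is mixed over $\Q$, so Lemma~\ref{lem_form} then shows that the signed canonical basis element $[P]$ occurs in $[X]$. If $\T_\mu$ were mixed over $\Bbbk$, the decomposition of $X$ would give the same expansion, by Lemma~\ref{lem_tight}(a). A shift of $P$ would then be a summand of $X$ over $\Bbbk$, contrary to Lemma~\ref{lem_form}.

A connected diagram other than $A_1$ and $A_2$ has a multiple edge, or a full subdiagram that is a triangle or of type $A_3$. In each case we take all $k_s=1$.

\paragraph{A multiple edge.}
Suppose that $i_1$ and $i_2$ are joined by $m\ge2$ edges. Use case (I) with $r=2$, $l_2=l$ and $l_1=(m-1)l$. By \eqref{eq_diagonal}, in $H$ we have
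\[
e=\pm\Bigl(\sum_{j=0}^lx_1^{l-j}x_2^j\Bigr)^m=\pm\binom{l+m-1}{m-1}\,x_1^{(m-1)l}x_2^{\,l}.
\]
Choose $l\ge1$ so that $l+m-1$ is a power of $p$. Then the binomial coefficient is divisible by $p$.

\paragraph{A triangle, or type $A_3$.}
For a triangle, use case (I) with its three vertices. For a path $1-2-3$, use case (II) with $(i_1,i_2,i_3,i_4)=(2,1,3,2)$. Take all $n_s=p$. By \eqref{eq_diagonal},
\[
e=\pm\prod\Delta_{st},\qquad\Delta_{st}=\sum_{j=0}^{p-1}x_s^{p-1-j}x_t^j .
\]
The product runs over the pairs $12,13,23$ for the triangle, and over $12,13,24,34$ for the path. In both cases these pairs are the edges of a cycle.

In $H$ we have $x_s\Delta_{st}=x_t\Delta_{st}$ and $x_s^{p-1}\Delta_{st}=x_s^{p-1}x_t^{p-1}$. Remove one edge from the cycle. The remaining edges form a spanning tree, so in the presence of their factors all the variables may be identified. The removed factor can then be replaced by $p\,x_1^{p-1}$. Therefore
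\[
e=\pm p\prod_sx_s^{p-1}.
\]
This proves Proposition~\ref{prop_fail}(a).

\subsection{Nonsymmetric type}

Here it is enough to find $P$ and $X$ with
\begin{equation}\label{eq_bad}
e=0\text{ in }H,\qquad\ord(X)\ge2\delta .
\end{equation}
Indeed, suppose that $X$ is a sum of shifts $T\{j\}$ of tight objects, and let $M$ be the largest value of $|j|$. Since $X$ is self-dual, it has an endomorphism of degree $-2M$. Hence $M\le-\delta$. The nonzero map $P\to X$ of degree $\delta$ then yields a nonzero map $P\to T$ of degree at most $\delta+M\le0$, for some $T$. By Lemma~\ref{lem_tight}(b) we get $T\cong P$, contrary to Lemma~\ref{lem_form}.

Choose adjacent vertices $1,2$ with $d_1<d_2$. Put $a=-a_{12}$ and $c=ad_1$, the degree of a crossing of these two colours. Then $c$ is a multiple of $d_2$, so $c\ge d_2$ and $a\ge2$. Every monomial of $Q_{12}(x,y)$ other than $x^a$ is divisible by $y$.

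We compute $\ord(X)$ from the basis theorem, sorting diagrams by which strands are exchanged between factors of the same colour. Exchanging one strand between $\F_1^{(a-1)}$ and $\F_1$ contributes at least $-2(a-1)d_1$ to the degree, apart from crossings with other colours.

\paragraph{The case $d_1\nmid d_2$.}
By homogeneity $Q_{12}$ has no monomial linear in $y$. Take
\[
P=\F_1^{(a)}\F_2^{(2)},\qquad X=\F_1^{(a-1)}\F_2\F_1\F_2 .
\]
Then $e=Q_{12}(x,y)$ vanishes in $H=\Bbbk[x,y]/(x^a,y^2)$, and $\delta=d_1-d_2<0$.

A diagram in $\END(X)$ exchanges no strands, strands of colour $1$ only, strands of colour $2$ only, or strands of both colours. In each of the last three cases there are exactly two crossings between different colours. The lowest degrees in the four cases are
\[
0,\qquad2d_1,\qquad2c-2d_2,\qquad2d_1-2d_2 .
\]
All are at least $2\delta$, so \eqref{eq_bad} holds.

\paragraph{The case $d_1\mid d_2$.}
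Now $d_2\ge2d_1$. Use case (II) with
\[
P=\F_1^{(a)}\F_2^{(2)}\,\Theta\,\F_1^{(a)},\qquad X=\F_1^{(a-1)}\F_2\F_1\,\Theta\,\F_1\F_2\F_1^{(a-1)} .
\]
Let $x,x'$ be the dots on the two single strands of colour $1$, and let $y,y'$ be the dots of colour $2$. Then $e=Q_{12}(x,y)\,Q_{12}(x',y')$. It vanishes in $H$, because $x^a=(x')^a=yy'=0$ there. We have $\delta=2d_1-d_2\le0$.

For large $N$ we may ignore diagrams in which colour $1$ crosses the wall. If the strands of colour $2$ are not exchanged, each side of the wall contributes at least $0$ or at least $2d_1$, according to whether strands of colour $1$ are exchanged on that side. If they are exchanged, their crossing contributes $-2d_2$, and each side contributes at least $2c$ or at least $2d_1$. Thus $\ord(X)\ge4d_1-2d_2=2\delta$, and \eqref{eq_bad} holds. This proves Proposition~\ref{prop_fail}(b). \qed

\begin{rem}
Some condition on the parameters is needed in Theorem~\ref{thm_main}, even in characteristic zero. For a double edge with $Q_{12}=x^2+y^2$, take $P=\F_1^{(2)}\F_2^{(2)}$ and $X=\F_1\F_2\F_1\F_2$. Then $e=0$ in $H$, whereas $e\neq0$ for the geometric parameters. So $\R=\T_0$ is not mixed, and neither is $\UU$. This dependence of $\R$ on the parameters is known \cite{Kas2}.
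\end{rem}

\end{document}
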